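\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{open}{Open Question}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\ci}{\mathrm{circ}}

\begin{document}
\title[Current fluctuations for the SSEP on networks]{Universality of current
fluctuations for the SSEP\\ on arbitrary networks, with and without slow bonds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study all the cumulants and the large deviations of the stationary current of
the symmetric simple exclusion process on an arbitrary finite weighted graph
between two reservoirs. After division by the effective conductance, they converge
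to those of a long one-dimensional chain if and only if the voltage drop across a
bond tends to zero, on average with respect to the dissipated power. This proves
the universality predicted by Akkermans, Bodineau, Derrida and Shpielberg and
determines its exact range of validity. It covers every sequence of unweighted
graphs whose resistance diverges. In the presence of slow bonds we show that the
formula of Nazarov's circuit theory is always a lower bound for the generating
function, and that its error, at all orders, is controlled by two-point
correlations. The bounds are uniform over networks and no hydrodynamic limit is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

A basic question about a system held out of equilibrium by two reservoirs is the
law of the current that flows through it. For the symmetric simple exclusion
process (SSEP) on a long chain, Derrida, Dou\c cot and Roche \cite{DDR} computed
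the first cumulants and conjectured that the generating function of all of them is
asymptotically
\begin{equation}\label{eq:intro}
C\,\operatorname{arcsinh}^2\sqrt{\omega}\,.
\end{equation}
Here $C$ is the conductance of the chain, and $\omega$ is an explicit function of
the reservoir densities and of the Laplace parameter. The same expression had been
found for disordered quantum wires \cite{LLY}, and Bodineau and Derrida \cite{BD}
derived it from their additivity principle.

Akkermans, Bodineau, Derrida and Shpielberg \cite{ABDS} predicted that the geometry
plays no role: \eqref{eq:intro} should hold for large systems of any shape and
dimension. Their numerical results agree with this on squares but not on cubes, a
discrepancy they attributed to the size of the contacts. The variance predicted by
\eqref{eq:intro} has also been observed on fractals \cite{GTB}. The rigorous
approach to such questions goes through hydrodynamic large deviations, see
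\cite{BDGJL,BL,BGL}. It needs a lattice with a scaling limit, and does not by
itself give convergence of cumulants. To the best of our knowledge, there was no
theorem for general graphs and no criterion for when \eqref{eq:intro} is true.

Slow bonds are the simplest way to destroy \eqref{eq:intro}. Erhard, Franco,
Gon\c calves, Neumann and Tavares \cite{EFGNT} obtained the non-equilibrium density
fluctuations of the SSEP on $\bb Z$ with one bond of rate $\alpha/n$. Their proof
rests on a bound of order $\log n/n$ for the two-point correlation function, and
they asked whether this slow decay affects the fluctuations of the current. For a
chain between reservoirs, formulas for the generating function in the presence of
slow bonds have been proposed in the physics literature \cite{DHS,SJSS}. They are of
the type given by Nazarov's circuit theory of mesoscopic conductors \cite{N,NB}.

In this paper we treat an arbitrary finite network with two reservoirs. We prove
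that \eqref{eq:intro} and the circuit formula are lower bounds on every network. We
give a necessary and sufficient electrical condition for \eqref{eq:intro} to be
asymptotically exact. Finally, we show that the circuit formula is asymptotically
exact as soon as two-point correlations vanish, at whatever rate, in a way that is
stable under bounded changes of the conductances. A logarithmic loss such as the one
in \cite{EFGNT} is therefore harmless at every order. Our results concern the
long-time current in a finite network, and not the diffusive time scale on $\bb Z$
considered in \cite{EFGNT}.

The main difficulty is that a general network has no boxes over which to average and
no limiting equation. We explain how this is overcome while giving the outline of
the paper. Section~\ref{s2} contains the model, the results and three open
questions. In Section~\ref{s3} we study the two-point function through the discrete
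equation that it solves, as in \cite{Spohn,EFGNT}, and we bound it by moving one of
its arguments along the lines of the electrical current.

In Section~\ref{s4} we study the generating function. Its dependence on the single
parameter $\omega$, and the link with the Heisenberg ferromagnet, are known
\cite{DDR,LIW}. We use the stable polynomials of Borcea, Br\"and\'en and Liggett
\cite{BBL} in two ways. First, they locate the zeros of the generating function, as
was done for closed systems in \cite{Liggett,VR}. This makes it enough to prove
convergence on a small interval of values of $\omega$. Second, they show that the
Perron eigenvector is negatively correlated in every external field, and this gives
the lower bound.

For $\omega<0$ the generating function is minus the ground state energy of a
ferromagnet with twisted boundary conditions. In Section~\ref{s5}, which is the core
of the paper, we expand this energy around the best product state. This is in the
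spirit of spin-wave theory and of the relative entropy method, and the replacement
of a spin by an average is inspired by \cite{JM}. The new point is that the sets
over which we average are balls for a metric defined by the ground state itself.
The bonds around which these balls are too small are then controlled by the
two-point function. Section~\ref{s6} puts the pieces together.

\section{Statement of results}\label{s2}

\subsection{The model}
A \emph{network} $G$ consists of a finite set $V$ of \emph{sites}, two further
vertices $a,b$ called \emph{terminals}, and conductances $c_{xy}=c_{yx}\geq0$
between distinct vertices, with $c_{ab}=0$. A \emph{bond} is a pair $e=\{x,y\}$
with $c_e=c_{xy}>0$. We assume that $V$ is connected by the bonds it contains and
that each terminal belongs to some bond.

Fix densities $\rho_a,\rho_b\in[0,1]$, not both $0$ and not both $1$. The SSEP on
$G$ is the following irreducible Markov chain on $\{0,1\}^V$. For each bond
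$\{x,y\}\subset V$, the variables $\eta_x,\eta_y$ are exchanged at rate $c_{xy}$.
For each bond $\{x,z\}$ with $z\in\{a,b\}$, the variable $\eta_x$ is replaced at
rate $c_{xz}$ by an independent Bernoulli variable of mean $\rho_z$.

Let $Q_t$ be the net number of particles that have entered $b$ up to time $t$. As
recalled in Lemma~\ref{lem:omega}, there is a function $\mu=\mu_G$ on $(-1,\infty)$
such that, for all $\lambda\in\bb R$ and any initial law,
\begin{equation}\label{eq:mu}
\begin{gathered}
\lim_{t\to\infty}\frac1t\log\bb E\big[e^{\lambda Q_t}\big]\;=\;\mu(\omega)\,,\\
\omega=\omega(\lambda)\;=\;\rho_a(1-\rho_b)(e^\lambda-1)+\rho_b(1-\rho_a)(e^{-\lambda}-1)\,.
\end{gathered}
\end{equation}
The derivatives of $\mu(\omega(\lambda))$ at $\lambda=0$ are the cumulants of the
current per unit time.

\subsection{Voltage and correlations}
For a bond $e=\{x,y\}$ with an arbitrary fixed orientation, write
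$\nabla_ef=f_y-f_x$. The \emph{voltage} $u$ is defined by $u_a=1$, $u_b=0$ and
$\sum_yc_{xy}(u_y-u_x)=0$ for $x\in V$. The \emph{effective conductance} is
$C=\sum_ec_e(\nabla_eu)^2$.

Let $\varphi(x,y)$, $x\neq y$, be the covariance of $\eta_x$ and $\eta_y$ in the
stationary state with $(\rho_a,\rho_b)=(1,0)$. We set $\varphi(x,y)=0$ if $x$ or $y$
is a terminal, and write $\varphi(e)=\varphi(x,y)$ for $e=\{x,y\}$.

\begin{definition}
The \emph{mean square drop} and the \emph{mean correlation} of $G$ are
\begin{equation*}
\delta(G)\;=\;\frac1C\sum_ec_e(\nabla_eu)^4\,,\qquad
\kappa(G)\;=\;\frac1C\sum_ec_e(\nabla_eu)^2\,|\varphi(e)|\,.
\end{equation*}
We denote by $\bar\kappa(G)$ the supremum of $\kappa(G')$ over the networks $G'$
with the same vertices and conductances $c_e/2\leq c'_e\leq c_e$.
\end{definition}

Thus $\delta$ and $\kappa$ are averages over a bond chosen in proportion to the
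power it dissipates. They determine the \emph{Fano factor}
$F=\lim_t\mathrm{Var}(Q_t)/\bb E[Q_t]$, computed with $(\rho_a,\rho_b)=(1,0)$,
through an elementary identity.

\begin{proposition}\label{prop:fano}
On every network, $F=\frac13+\frac23\delta+2\kappa$ and $\kappa\leq5\delta^{1/5}$.
\end{proposition}

\subsection{Exact bounds}
Let $\mu_*(\omega)=\operatorname{arcsinh}^2\sqrt\omega$. This means that
$\mu_*(\sinh^2\theta)=\theta^2$ for $\theta\geq0$ and
$\mu_*(-\sin^2\theta)=-\theta^2$ for $0\leq\theta<\pi/2$. For the same values of
$\theta$, define the \emph{circuit functional} by
\begin{equation}\label{eq:circ}
\begin{aligned}
\mu_\ci(\sinh^2\theta)&\;=\;\min_h\sum_ec_e\sinh^2(\nabla_eh)\,,\\
\mu_\ci(-\sin^2\theta)&\;=\;-\min_h\sum_ec_e\sin^2(\nabla_eh)\,,
\end{aligned}
\end{equation}
where $h$ ranges over the functions with values in $[0,\theta]$ such that
$h_a=\theta$ and $h_b=0$.

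Let $\mc P$ be the set of functions of the form
\begin{equation}\label{eq:P}
\omega\;\longmapsto\;\int_{[0,1]}\frac{\log(1+\omega T)}{T}\,m(dT)\,,
\end{equation}
where $m$ is a probability measure and the integrand equals $\omega$ at $T=0$. These
functions are analytic on $\mc U=\bb C\setminus(-\infty,-1]$ and locally uniformly
bounded there. The Taylor coefficients at $0$ give the moments of $m$, so $m$ is
unique. Comparing Taylor series shows that $\mu_*\in\mc P$, with
$m_*(dT)=dT/(2\sqrt{1-T})$. The measure $m_*(dT)/T$ is Dorokhov's distribution of
transmission eigenvalues \cite{Dor}.

\begin{theorem}[Exact bounds]\label{thm:exact}
On every network, $\mu/C$ and $\mu_\ci/C$ belong to $\mc P$, and
\begin{equation*}
C\mu_*(\omega)\;\leq\;\mu_\ci(\omega)\;\leq\;\mu(\omega)\;\leq\;C\omega
\qquad\text{for all }\omega>-1\,.
\end{equation*}
\end{theorem}

We denote by $m_G$ the measure which represents $\mu_G/C$.

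\subsection{Universality}
Our first main result is the following.

\begin{theorem}[Universality]\label{thm:univ}
For each compact set $\mc K\subset\mc U$ there are $K,q>0$, depending only on
$\mc K$, such that on every network
\begin{equation}\label{eq:univ}
\sup_{\omega\in\mc K}\Big|\frac{\mu(\omega)}{C}-\mu_*(\omega)\Big|\;\leq\;K\,\delta(G)^q\,.
\end{equation}
For a sequence of networks $G_n$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\delta(G_n)\to0$;
\item[(ii)] $\mu_{G_n}(\omega)/C_n\to\operatorname{arcsinh}^2\sqrt\omega$ for all $\omega>-1$;
\item[(iii)] $m_{G_n}\to m_*$ weakly;
\item[(iv)] the Fano factor tends to $1/3$.
\end{enumerate}
\end{theorem}

By Cauchy's formula, \eqref{eq:univ} gives the convergence of every cumulant, for
all reservoir densities. Here are three examples.

\smallskip
$\bullet$ Suppose that $c_e\geq1$ for all bonds. No bond carries more than the total
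current $C$, so $\delta\leq C^2$. Hence \emph{universality holds on every sequence
of unweighted graphs whose effective resistance diverges}, with no assumption on
degrees, dimension or regularity.

$\bullet$ Attach the terminals by one unit bond each to opposite corners of the box
$\{1,\dots,L\}^d$. Each of these bonds carries the whole current, so
$C^3\leq\delta\leq C^2$. Since $C\to0$ exactly when $d\leq2$, universality holds for
squares and fails for cubes. This accounts for the observations of \cite{ABDS}.

$\bullet$ If the terminals are attached to all the sites of two opposite faces, then
$\delta=(L+1)^{-2}$, and universality holds in every dimension.

\subsection{Slow bonds}
When $\delta$ does not vanish, some bonds carry a macroscopic voltage drop. Our
second main result covers this case.

\begin{theorem}[Circuit theory]\label{thm:circ}
For each compact set $\mc K\subset\mc U$ there are $K,q>0$, depending only on
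$\mc K$, such that on every network
\begin{equation}\label{eq:circbound}
\sup_{\omega\in\mc K}\big|\mu(\omega)-\mu_\ci(\omega)\big|\;\leq\;K\,C\,\bar\kappa(G)^q\,.
\end{equation}
Conversely, $\mu''(0)-\mu_\ci''(0)=2C\kappa(G)$.
\end{theorem}

Consider a class of sequences of networks which is stable under multiplying the
conductances by factors bounded away from $0$ and $\infty$. By the theorem,
$\mu-\mu_\ci=o(C)$ throughout the class if and only if $\kappa\to0$ throughout the
class. The next definition gives a geometric way to check this.

\begin{definition}
An \emph{$M$-anchor} of a bond $e$ is a self-avoiding path which starts at one
endpoint of $e$, does not visit the other, and either ends at a terminal or consists
of $M$ sites. Its \emph{resistance} is the sum of $1/c_{e'}$ over its bonds. Let
$r_M(G)$ be the least $r$ such that every bond has an $M$-anchor of resistance at
most $r$.
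\end{definition}

\begin{corollary}\label{cor:slow}
\begin{enumerate}
\item[(i)] If $C_n\,r_M(G_n)\to0$ for every $M$, then $(\mu-\mu_\ci)/C_n\to0$ locally
uniformly on $\mc U$.
\item[(ii)] Let $G_n$ be a chain of $n$ bonds from $a$ to $b$. Suppose that $k$ of
them, at mutual distances tending to infinity, have conductances
$\alpha_1/n,\dots,\alpha_k/n$, and that the others have conductance one. Then
\begin{equation}\label{eq:chain}
\lim_{n\to\infty}n\,\mu_{G_n}(\sinh^2\theta)\;=\;
\min_{\substack{\theta_0,\dots,\theta_k\geq0\\ \theta_0+\dots+\theta_k=\theta}}
\Big\{\theta_0^2+\sum_{i=1}^k\alpha_i\sinh^2\theta_i\Big\}\,.
\end{equation}
For $\omega=-\sin^2\theta$ the limit is minus the same minimum with $\sin$ in place
of $\sinh$. All the cumulants, multiplied by $n$, converge.
\item[(iii)] Take $N_n$ copies of this chain with common terminals, and connect them
by arbitrary bonds between sites at the same position. Then {\rm(ii)} holds for
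$\mu/N_n$. This covers boxes with flat slow membranes in any dimension.
\end{enumerate}
\end{corollary}

Formula \eqref{eq:chain} with two slow bonds at the ends is the prediction of
\cite{DHS}. The limits in size and in time can also be taken together.

\begin{corollary}[Large deviations]\label{cor:ldp}
Suppose that $\mu_{G_n}/C_n$ converges pointwise to a function $\mu_\infty$, and that
$t_nC_n/|V_n|\to\infty$. Then, for arbitrary initial laws, $Q_{t_n}/(t_nC_n)$
satisfies a large deviation principle with speed $t_nC_n$ and rate function
$I(j)=\sup_\lambda\{\lambda j-\mu_\infty(\omega(\lambda))\}$.
\end{corollary}

We have not tried to optimize exponents. The following questions are not answered here.

\begin{open}
What are the best exponents in \eqref{eq:univ} and \eqref{eq:circbound}?
\end{open}
\begin{open}
Does Theorem~\ref{thm:circ} extend to the joint law of the currents through three or
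more terminals, as predicted in \cite{NB}?
\end{open}
\begin{open}
Is there an analogue of Theorem~\ref{thm:univ} for models with positive
correlations, such as the inclusion process?
\end{open}

\section{Estimates on the correlations}\label{s3}

In this section $(\rho_a,\rho_b)=(1,0)$, and we put $\eta_a=1$, $\eta_b=0$. In the
stationary state $\bb E[\eta_x]=u_x$.

\subsection{The discrete equation}
A \emph{pair function} is a symmetric function of two distinct vertices which
vanishes when one of them is a terminal. For such a function let
\begin{equation*}
\mc E(f)\;=\;\sum_{e=\{x,z\}}c_e\sum_{y\in V\setminus e}\big(f(x,y)-f(z,y)\big)^2\,.
\end{equation*}

\begin{lemma}\label{lem:green}
We have $\varphi\leq0$ and $\mc E(\varphi)=C\kappa$. For every pair function $f$,
\begin{equation}\label{eq:green}
\sum_ec_e(\nabla_eu)^2f(e)\;\leq\;\sqrt{C\kappa\,\mc E(f)}\,.
\end{equation}
\end{lemma}

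\begin{proof}
For distinct $x,y\in V$ let
\begin{equation*}
\mathbf Bf(x,y)=\sum_{z\neq x,y}c_{xz}\big(f(z,y)-f(x,y)\big)
+\sum_{z\neq x,y}c_{yz}\big(f(x,z)-f(x,y)\big)\,.
\end{equation*}
By stationarity, $\mathbf B$ annihilates $(x,y)\mapsto\bb E[\eta_x\eta_y]$. Since $u$
is harmonic, $\mathbf B$ maps $u_xu_y$ to $-c_{xy}(u_x-u_y)^2$. Therefore
$\mathbf B\varphi(x,y)=c_{xy}(u_x-u_y)^2$, and $\varphi\leq0$ by the maximum
principle. Summing by parts over unordered pairs gives
$\sum_ec_e(\nabla_eu)^2f(e)=-\mc E(f,\varphi)$. Take $f=-\varphi$, and then apply the
Cauchy--Schwarz inequality.
\end{proof}

\subsection{Anchors}
\begin{lemma}\label{lem:anchor}
On every network, $\kappa\leq5\delta^{1/5}$, and $\kappa\leq\frac1{2\sqrt M}+Cr_M$ for
every $M$.
\end{lemma}

\begin{proof}
Write $\mc E(\varphi)=\sum_ec_eD_e$, where $D_e$ is the inner sum in the definition
of $\mc E$. Let $\gamma$ be an $M$-anchor of $e=\{x,y\}$ starting at $x$. We claim that
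\begin{equation}\label{eq:anchor}
|\varphi(e)|\;\leq\;\frac1{4\sqrt M}+\sum_{e'\in\gamma}\sqrt{D_{e'}}\,.
\end{equation}
We may assume that $y\in V$. For each vertex $z$ of $\gamma$, the difference
$|\varphi(x,y)-\varphi(z,y)|$ is at most the sum in \eqref{eq:anchor}. This proves the
claim if $\gamma$ ends at a terminal. Otherwise let $\bar\eta$ be the average of
$\eta$ over the $M$ sites of $\gamma$. Since $\varphi\leq0$, we have
$\mathrm{Var}(\bar\eta)\leq1/(4M)$. The average of $|\varphi(z,y)|$ over $\gamma$
equals $|\mathrm{Cov}(\bar\eta,\eta_y)|\leq1/(4\sqrt M)$, and the claim follows.

If $\gamma$ has resistance at most $r_M$, the sum in \eqref{eq:anchor} is at most
$\sqrt{r_MC\kappa}$. Averaging over $e$ gives
$\kappa\leq1/(4\sqrt M)+\sqrt{r_MC\kappa}$, which implies the second assertion.

For the first assertion, orient each bond with $\nabla_eu\neq0$ in the direction of
decreasing voltage, and let $i_e=c_e|\nabla_eu|$. Let $\Gamma=(e_1,e_2,\dots)$ be the
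random path from $a$ to $b$ which leaves each vertex through an outgoing bond chosen
with probability proportional to $i_e$. Since $i$ is an acyclic flow of strength $C$,
we have $\mathbf P(e\in\Gamma)=i_e/C$. Put $\tau_j=|\nabla_{e_j}u|$, with $\tau_j=0$ if
$e_j$ is not defined. Conditionally on $e\in\Gamma$, the part of $\Gamma$ following
$e$, stopped at $b$ or at its $M$-th vertex, is an $M$-anchor of $e$. We average
\eqref{eq:anchor} over this anchor, multiply by $c_e(\nabla_eu)^2$ and sum over $e$.
This gives
\begin{equation*}
C\kappa\;\leq\;\frac{C}{4\sqrt M}+\sum_{e}w_{e}\sqrt{D_{e}}\,,\qquad
w_{e}\;=\;C\,\mathbf E\Big[\sum_j\mathbf 1_{\{e_j=e\}}\sum_{k=1}^M\tau_{j-k}\Big]\,.
\end{equation*}
Apply the Cauchy--Schwarz inequality to the expectation, and then the H\"older and
Minkowski inequalities to the sum over $j$:
\begin{equation*}
\sum_e\frac{w_e^2}{c_e}\;\leq\;C\,\mathbf E\Big[\sum_j\tau_j\Big(\sum_{k=1}^M\tau_{j-k}\Big)^2\Big]
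\;\leq\;CM^2\,\mathbf E\Big[\sum_j\tau_j^3\Big]\;=\;CM^2\delta\,.
\end{equation*}
Hence $\kappa\leq1/(4\sqrt M)+\sqrt{M^2\delta\kappa}$, so that
$\kappa\leq1/(2\sqrt M)+M^2\delta$. Since $\delta\leq1$, the choice
$M=\lceil\delta^{-2/5}\rceil$ finishes the proof.
\end{proof}

\subsection{The first two cumulants}
\begin{proof}[Proof of Proposition~\ref{prop:fano}]
The process $Q_t+\sum_{x\in V}(1-u_x)\eta_x(t)$ increases by $u_x-u_y$ when a particle
jumps from $x$ to $y$. Its drift is $\sum_ec_e\nabla_e\eta\,\nabla_eu=C$. Thus
$\bb E[Q_t]/t\to C$. The quadratic variation of the associated martingale gives
\begin{equation*}
CF\;=\;\sum_{e=\{x,y\}}c_e(\nabla_eu)^2\big(u_x+u_y-2u_xu_y-2\varphi(e)\big)\,.
\end{equation*}
Let $p(s)=s^2-\frac23s^3$. Then
$\nabla_ep(u)=\nabla_eu\,\big(u_x+u_y-2u_xu_y-\frac23(\nabla_eu)^2\big)$, while
$\sum_ec_e\nabla_eu\,\nabla_ep(u)=C(p(1)-p(0))=C/3$ because $u$ is harmonic. This
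proves the identity. The inequality is part of Lemma~\ref{lem:anchor}.
\end{proof}

\section{Estimates on the generating function}\label{s4}

\subsection{Reduction to one parameter}
Identify measures on $\{0,1\}^V$ with vectors of $(\bb R^2)^{\otimes V}$. Let $P_e$
exchange the two factors of a bond $e\subset V$. For a $2\times2$ matrix $\Pi$, let
$\Pi^x$ be its action on the factor $x$. The vector
$\bb E[e^{\lambda Q_t};\eta(t)=\cdot\,]$ evolves under the matrix
\begin{equation}\label{eq:tilt}
\mathbf L\;=\;\sum_{e\subset V}c_e(P_e-1)+\sum_{z\in\{a,b\}}\sum_{x\in V}c_{xz}(\Pi_z^x-1)\,,
\qquad \Pi_z=r_z\,l_z^{\top}\,,
\end{equation}
where $r_a=(1-\rho_a,\rho_a)$, $l_a=(1,1)$, $r_b=(1-\rho_b,\rho_be^{-\lambda})$ and
$l_b=(1,e^\lambda)$. By the Perron--Frobenius theorem, the limit in \eqref{eq:mu} is
the eigenvalue of $\mathbf L$ with largest real part.

Let $v_\theta=(\cos\theta,\sin\theta)$. Denote by $H_\theta$ the symmetric matrix
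$-\mathbf L$ obtained with $\Pi_a=v_\theta v_\theta^\top$ and $\Pi_b=v_0v_0^\top$, and by
$E(\theta)$ its least eigenvalue.

\begin{lemma}\label{lem:omega}
The limit in \eqref{eq:mu} depends only on $\omega$, and
$\mu(-\sin^2\theta)=-E(\theta)$ for $0<\theta<\pi/2$. Moreover, for any initial law,
\begin{equation}\label{eq:finite}
\big|\log\bb E[e^{\lambda Q_t}]-t\mu(\omega)\big|\;\leq\;|\lambda|\,|V|\,.
\end{equation}
\end{lemma}

\begin{proof}
We have $l_a\cdot r_a=l_b\cdot r_b=1$ and $(l_a\cdot r_b)(l_b\cdot r_a)=1+\omega>0$.
If $\omega\neq0$, then $r_a,r_b$ form a basis. Rescale $r_b$ and $l_b$, keeping $\Pi_b$
fixed, so that $l_a\cdot r_b=1$. In this basis $l_a=(1,1)$ and $l_b=(1+\omega,1)$. So
$\omega$ determines the pair $(\Pi_a,\Pi_b)$ up to conjugation by one matrix $g$.
Since $g^{\otimes V}$ commutes with every $P_e$, it determines the spectrum of
$\mathbf L$. The case $\omega=0$ follows by continuity. The same argument applies to
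$H_\theta$, for which $1+\omega=\cos^2\theta$.

Run two copies of the process with the same clocks and the same Bernoulli variables.
No discrepancy is created, and each one leaves the system at most once, so the two
currents differ by at most $|V|$. When the initial law is the normalized Perron
eigenvector, $\bb E[e^{\lambda Q_t}]=e^{t\mu}$. This gives \eqref{eq:finite}.
\end{proof}

\subsection{Zeros and negative correlations}
From now on we take $(\rho_a,\rho_b)=(1,0)$, so that $1+\omega=e^\lambda$. A real
polynomial is \emph{stable} if it does not vanish when all its variables have
positive imaginary part. We use the following facts from \cite{BBL}.
\begin{enumerate}
\item[(S1)] If $f$ is stable and has degree at most one in each variable, $\tau$ is a
transposition of two variables and $p\in[0,1]$, then $(1-p)f+p\,f\circ\tau$ is stable.
\item[(S2)] The following operations turn stable polynomials into stable polynomials
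or zero: giving a real value to a variable, identifying variables, multiplying a
variable by a positive constant, and taking limits with bounded degree.
\item[(S3)] If a probability measure on $\{0,1\}^V$ has a stable generating
polynomial, then distinct coordinates have non-positive covariance.
\end{enumerate}

\begin{lemma}\label{lem:stable}
We have $\mu/C\in\mc P$. For every $\omega>-1$, the Perron eigenvector $\Psi$ of
$\mathbf L$ has a stable generating polynomial $\sum_\eta\Psi(\eta)\prod_xz_x^{\eta_x}$.
\end{lemma}

\begin{proof}
Start from the empty configuration. Approximate the process on $[0,t]$ by $k$ sweeps
through the bonds, in which the bond $e$ is updated with probability $c_et/k$. An
update of $\{x,a\}$ is an exchange of $x$ with a new occupied site, whose variable is
then set to $1$. An update of $\{x,b\}$ is an exchange of $x$ with a new empty site,
whose variable we keep. At the end we set all the kept variables equal to $w$. By
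(S1) and (S2), the polynomial $\bb E[w^{Q}\prod_xz_x^{\eta_x}]$ of the approximating
chain is stable. For $w>0$ it converges, as $k\to\infty$, to that of the true process
at time $t$, because $Q$ is dominated by a binomial variable with bounded mean. Fix
$w=1+\omega$, normalize, and let $t\to\infty$. This proves the second assertion.

Now set all the $z_x$ equal to $1$. The polynomial $\bb E[w^Q]$ has real zeros and
non-negative coefficients, so it equals $\prod_i(1-T_i+T_iw)$ with $T_i\in(0,1]$. Thus
$\log\bb E[(1+\omega)^Q]$ has the form \eqref{eq:P} with the finite measure
$\sum_iT_i\delta_{T_i}$, whose mass is $\bb E[Q]$. Divide by $t$ and take weak limit
points, first as $k\to\infty$ and then as $t\to\infty$. Since $\bb E[Q_t]/t\to C$, the
first assertion follows.
\end{proof}

\subsection{The lower bound}
\begin{proposition}\label{prop:lower}
We have $\mu(\omega)\geq\mu_\ci(\omega)$ for all $\omega>-1$.
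\end{proposition}

\begin{proof}
For $\omega=-\sin^2\theta$, note that the energy of the unit vector
$\bigotimes_xv_{h_x}$ for $H_\theta$ is $\sum_ec_e\sin^2(\nabla_eh)$. The claim follows
from Lemma~\ref{lem:omega}.

Let $\omega=\sinh^2\theta>0$. For $z\in(0,\infty)^V$, set $z_a=1$, $z_b=\cosh^2\theta$,
and let $\pi_z$ be the probability measure proportional to
$\Psi(\eta)\prod_xz_x^{\eta_x}$. Pairing the equation $\mathbf L\Psi=\mu\Psi$ with the
function $\prod_xz_x^{\eta_x}$ gives
\begin{equation*}
\mu\;=\;\sum_{(x,y)}c_{xy}\,\pi_z\big[\eta_x(1-\eta_y)\big]\Big(\frac{z_y}{z_x}-1\Big)\,,
\end{equation*}
where the sum runs over ordered pairs of vertices. Let $\rho_x=\pi_z[\eta_x]$. By
Lemma~\ref{lem:stable}, (S2) and (S3), the covariances under $\pi_z$ are non-positive.
Since $z_y/z_x+z_x/z_y\geq2$, we obtain
\begin{equation}\label{eq:HJ}
\mu\;\geq\;\mc H(\rho,z)\;:=\;\sum_{(x,y)}c_{xy}\,\rho_x(1-\rho_y)\Big(\frac{z_y}{z_x}-1\Big)\,.
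\end{equation}
The vector $\Psi$ is strictly positive, so every $\rho\in(0,1)^V$ is the mean of some
$\pi_z$. Hence $\mu\geq\inf_z\mc H(\rho,z)$ for every such $\rho$.

Let $h$ be the minimizer in \eqref{eq:circ}. By Lemma~\ref{lem:A1}, for $x\in V$ we have
$0<h_x<\theta$ and $\sum_yc_{xy}\sinh2(h_x-h_y)=0$. Choose
\begin{equation*}
\rho_x=\frac{\sinh h_x\cosh(\theta-h_x)}{\sinh\theta}\,,\qquad
z^*_x=\frac{\cosh\theta\,\cosh(\theta-h_x)}{\cosh h_x}\,.
\end{equation*}
These have the right values at the terminals, and
$1-\rho_x=\cosh h_x\sinh(\theta-h_x)/\sinh\theta$. The addition formulas give
\begin{gather*}
\rho_x(1-\rho_y)\frac{z^*_y}{z^*_x}-\rho_y(1-\rho_x)\frac{z^*_x}{z^*_y}
\;=\;\frac{\sinh2\theta}{4\sinh^2\theta}\,\sinh2(h_x-h_y)\,,\\
1-\rho_x+\rho_x\frac{z^*_y}{z^*_x}\;=\;\frac{\cosh h_x}{\cosh h_y}\,\cosh(h_x-h_y)\,.
\end{gather*}
By the first identity, $z^*$ is a critical point of $\mc H(\rho,\cdot)$. This function
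is convex in $\log z$, so $z^*$ is a minimizer. The contribution of the bond $\{x,y\}$
to $\mc H(\rho,z)$ can be written as
\begin{equation*}
c_{xy}\Big[\Big(1-\rho_x+\rho_x\frac{z_y}{z_x}\Big)\Big(1-\rho_y+\rho_y\frac{z_x}{z_y}\Big)-1\Big]\,.
\end{equation*}
By the second identity, it equals $c_{xy}\sinh^2(h_x-h_y)$ at $z^*$. Therefore
$\inf_z\mc H(\rho,z)=\mu_\ci(\omega)$.
\end{proof}

\section{Estimate on the ground state energy}\label{s5}

Fix $0<\theta\leq1/40$ and write $E_\ci(\theta)=-\mu_\ci(-\sin^2\theta)$. Let $h$ be the
minimizer in \eqref{eq:circ}, and put
\begin{equation*}
\vartheta_e=\nabla_eh\,,\qquad g_e=c_e\vartheta_e^2\,,\qquad
c'_e=c_e\,\frac{\sin2\vartheta_e}{2\vartheta_e}\in[c_e/2,c_e]\,,
\end{equation*}
with $c'_e=c_e$ if $\vartheta_e=0$. By Lemma~\ref{lem:A1}, $h/\theta$ is the voltage of
the network $G^\theta$ with conductances $c'$. Testing \eqref{eq:circ} with $\theta u$
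gives
\begin{equation}\label{eq:sumg}
\tfrac12\sum_eg_e\;\leq\;E_\ci(\theta)\;\leq\;C\theta^2\,.
\end{equation}

\begin{proposition}\label{prop:main}
On every network,
\begin{equation*}
0\;\leq\;E_\ci(\theta)-E(\theta)\;\leq\;80\,C\theta^2\,\kappa(G^\theta)^{1/6}\,.
\end{equation*}
\end{proposition}

\begin{proof}
The first inequality is in Proposition~\ref{prop:lower}. Let $\psi$ be a real unit
eigenvector of $H_\theta$ with eigenvalue $E(\theta)$, and write
$\kappa'=\kappa(G^\theta)$. The proof has four steps.

\smallskip\noindent\textbf{1st Step: expansion around the product state.}
At the site $x$ we use the orthonormal basis $v_{h_x},v_{h_x+\pi/2}$, labelled $0,1$.
In these coordinates $\psi$ is a function on $\{0,1\}^V$. Let $s_x$ be the operator on
the factor $x$ which sends the basis vector $1$ to the basis vector $0$ and
annihilates the basis vector $0$. Put
\begin{equation*}
A_x=\<\psi,s_x\psi\>\,,\qquad n_x=\|s_x\psi\|^2\,,\qquad B_{xy}=\<\psi,s_xs_y\psi\>\,.
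\end{equation*}
For a bond $e$ oriented from $x$ to $y$, let $\psi_{ij}$ be the restriction of $\psi$ to
the configurations with label $i$ at $x$ and $j$ at $y$, seen as a function of the
remaining labels. A terminal always carries the label $0$. Accordingly $A$, $n$ and
$B$ are zero when they involve a terminal. Let
\begin{equation*}
D_e=\|\psi_{01}-\psi_{10}\|^2\,,\qquad\mc D=\sum_ec_eD_e\,.
\end{equation*}

The quadratic form of $1-P_e$ is the squared norm of the contraction of the two
factors with the determinant. The same is true of $1-\Pi_z^x$, with the vector $v_{h_z}$
in place of one factor. Since $\det(v_\alpha,v_\beta)=\sin(\beta-\alpha)$, we obtain
\begin{equation*}
E(\theta)\;=\;\sum_ec_e\,\big\|\sin\vartheta_e\,(\psi_{00}+\psi_{11})
+\cos\vartheta_e\,(\psi_{01}-\psi_{10})\big\|^2\,.
\end{equation*}
We expand the square using the identities
\begin{align*}
\|\psi_{00}+\psi_{11}\|^2&=1-\|\psi_{01}\|^2-\|\psi_{10}\|^2+2B_{xy}\,,\\
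\<\psi_{00}+\psi_{11},\psi_{01}-\psi_{10}\>&=A_y-A_x+2\<\psi_{11},\psi_{01}-\psi_{10}\>\,.
\end{align*}
The linear terms cancel: $\sum_ec_e\sin(2\vartheta_e)\nabla_eA=0$, because $h$ is
harmonic for $c'$ and $A$ vanishes at the terminals. We also have
$\cos^2\vartheta_e\geq3/4$, $\|\psi_{01}\|^2+\|\psi_{10}\|^2\leq n_x+n_y$, and
\begin{equation*}
\big|2\sin(2\vartheta_e)\<\psi_{11},\psi_{01}-\psi_{10}\>\big|
\;\leq\;4|\vartheta_e|\sqrt{n_xD_e}\;\leq\;\tfrac14D_e+16\,\vartheta_e^2\,n_x\,.
\end{equation*}
Therefore
\begin{equation}\label{eq:expand}
E(\theta)-E_\ci(\theta)\;\geq\;\tfrac12\mc D-17\,\mc N-2|\mc B|\,,
\end{equation}
where
\begin{equation*}
\mc N=\sum_{e=\{x,y\}}g_e(n_x+n_y)\,,\qquad
\mc B=\sum_{e=\{x,y\}}c_e\sin^2(\vartheta_e)\,B_{xy}\,.
\end{equation*}

\smallskip\noindent\textbf{2nd Step: a Hardy inequality.}
We show that
\begin{equation}\label{eq:hardy}
\mc N\;\leq\;16\,\theta^2\,\mc D\,.
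\end{equation}
Let $f_x=\sqrt{n_x}$. For $e=\{x,y\}$, the numbers $f_x$ and $f_y$ are the norms of
$(\psi_{10},\psi_{11})$ and $(\psi_{01},\psi_{11})$. Hence
\begin{equation}\label{eq:lip}
|\nabla_ef|\;\leq\;\sqrt{D_e}\,.
\end{equation}
The function $hf^2$ vanishes at the terminals, so
\begin{equation*}
0=\sum_ec'_e\vartheta_e\nabla_e(hf^2)
=\sum_{e=\{x,y\}}c'_e\Big[\vartheta_e^2\,\frac{f_x^2+f_y^2}2
+\vartheta_e\,\frac{h_x+h_y}2\,(f_x+f_y)\nabla_ef\Big]\,.
\end{equation*}
Let $X=\sum_ec'_e\vartheta_e^2(f_x^2+f_y^2)$. The Cauchy--Schwarz inequality gives
$X/2\leq\theta\sqrt{2X\mc D}$, that is, $X\leq8\theta^2\mc D$. Since $\mc N\leq2X$, this
proves \eqref{eq:hardy}.

\smallskip\noindent\textbf{3rd Step: the pair term.}
Fix an integer $M\geq1$. We show that
\begin{equation}\label{eq:pair}
|\mc B|\;\leq\;2\,\mc N+\frac{11}M\sum_eg_e+6\,\theta^2M^{5/2}\sqrt{C\kappa'\mc D}\,.
\end{equation}
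We start with an averaging inequality. Let $y\in V$, and let $0\leq p_z\leq1/M$ be
weights on $V\setminus\{y\}$ with sum at most one. Then
\begin{equation}\label{eq:avg}
\Big|\sum_zp_zB_{zy}\Big|\;\leq\;\frac12\Big(n_y+\sum_zp_zn_z+\frac1M\Big)\,.
\end{equation}
Indeed, with $Y=\sum_zp_zs_z$ the left-hand side is at most $\|Y^\top\psi\|\sqrt{n_y}$.
Operators on different factors commute and $s_zs_z^\top-s_z^\top s_z\leq1$. Thus
$\|Y^\top\psi\|^2\leq\|Y\psi\|^2+\sum_zp_z^2\leq\sum_zp_zn_z+1/M$, and \eqref{eq:avg}
follows.

Only the bonds $e\subset V$ with $g_e>0$ contribute to $\mc B$. We split them into three
classes.

\smallskip\emph{Light bonds.}
Let $g_y=\sum_{e\ni y}g_e$. Call $e$ \emph{light} if $g_e\leq g_y/M$ for one of its
endpoints $y$, and assign $e$ to one such endpoint. Apply \eqref{eq:avg} at each $y$,
with $p_z=c_e\sin^2(\vartheta_e)/g_y$ for the bonds $e=\{z,y\}$ assigned to $y$ and
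$p_z=0$ otherwise. Multiplying by $g_y$ and summing over $y$, we see that the light
bonds contribute at most $\mc N+M^{-1}\sum_eg_e$ to $|\mc B|$. The other bonds are
called \emph{heavy}. Each site belongs to at most $M$ of them.

\smallskip\emph{Good bonds.}
Let $d$ be the shortest path pseudo-distance on the vertices when the bond $e$ has
length $\sqrt{D_e}$. Put $U(x)=\{z:d(x,z)\leq1/M\}$. Call a heavy bond $\{x,y\}$
\emph{good} if $U(x)$ or $U(y)$ contains a terminal or more than $M$ sites. We claim that
a good bond satisfies
\begin{equation}\label{eq:good}
|B_{xy}|\;\leq\;n_x+n_y+\frac{10}M\,.
\end{equation}
If $U(x)$ contains a terminal, then $|B_{xy}|\leq f_x\leq1/M$ by \eqref{eq:lip}. Suppose
instead that $U(x)$ contains no terminal and more than $M$ sites. Let $S_{xz}$ be the
orthogonal operator which exchanges the labels at $x$ and $z$. For a bond $e\subset V$
we have $\|\psi-S_e\psi\|^2=2D_e$. For $z\in U(x)$, a shortest path from $x$ to $z$ stays
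in $U(x)$, and $S_{xz}$ is a product of the operators $S_e$ along this path, each used at
most twice. Hence $\|\psi-S_{xz}\psi\|\leq3/M$. If $z\neq y$, conjugation by $S_{xz}$
turns $s_xs_y$ into $s_zs_y$ and $s_x^\top s_x$ into $s_z^\top s_z$. It follows that
\begin{equation*}
|B_{xy}-B_{zy}|\leq6/M\,,\qquad n_z\leq n_x+6/M\,.
\end{equation*}
Now apply \eqref{eq:avg} with equal weights on $M$ sites of $U(x)\setminus\{y\}$. This
proves \eqref{eq:good}. So the good bonds contribute at most
$\mc N+10M^{-1}\sum_eg_e$ to $|\mc B|$.

\smallskip\emph{Bad bonds.}
These are the remaining heavy bonds. Define
\begin{equation*}
\Phi(z,z')\;=\;\max_{(x,y)}\Big(\frac1{2M}-d(z,x)-d(z',y)\Big)_+\,,
\end{equation*}
where the maximum runs over the bad bonds with both orientations, and $\Phi=0$ if there
are none. The endpoints of a bad bond are at distance more than $1/M$ from the terminals,
so $\Phi$ is a pair function. It equals $1/(2M)$ on bad bonds, and it is $1$-Lipschitz
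for $d$ in each argument.

For fixed $z$, there are at most $M^3$ sites $z'$ with $\Phi(z,z')>0$. Indeed, the
endpoints $x$ of bad bonds with $d(z,x)<1/(2M)$ all lie in $U(x_1)$, where $x_1$ is any
one of them, so there are at most $M$. Each of them belongs to at most $M$ bad bonds
$\{x,y\}$, and $z'$ must lie in one of the sets $U(y)$, which have at most $M$ elements.
Consequently $\mc E(\Phi)\leq2M^3\mc D$.

We apply \eqref{eq:green} to $\Phi$ in the network $G^\theta$. Its voltage is $h/\theta$,
its conductances lie between $c/2$ and $c$, and its effective conductance is at most
$C$. This gives
\begin{equation*}
\frac1{2M}\sum_{e\text{ bad}}g_e\;\leq\;2\sum_ec'_e\vartheta_e^2\,\Phi(e)
\;\leq\;2\theta^2\sqrt{2M^3\,C\kappa'\mc D}\,.
\end{equation*}
Since $|B_{xy}|\leq1$, the bad bonds contribute at most the last term of
\eqref{eq:pair}. This proves \eqref{eq:pair}.

\smallskip\noindent\textbf{4th Step: conclusion.}
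We have $21\cdot16\,\theta^2\leq1/4$. Combining \eqref{eq:sumg}, \eqref{eq:expand},
\eqref{eq:hardy} and \eqref{eq:pair}, we get
\begin{align*}
E_\ci(\theta)-E(\theta)
&\;\leq\;\frac{44\,C\theta^2}M+12\,\theta^2M^{5/2}\sqrt{C\kappa'\mc D}-\frac14\mc D\\
&\;\leq\;C\theta^2\Big(\frac{44}M+144\,\theta^2M^5\kappa'\Big)\,.
\end{align*}
Here $144\,\theta^2\leq1$ and $\kappa'\leq1$. Take $M=\lceil(\kappa')^{-1/6}\rceil$, or let
$M\to\infty$ if $\kappa'=0$.
\end{proof}

\section{Proof of the main theorems}\label{s6}

Let $J=[-\sin^2(1/40),0]$. The next lemma carries estimates from $J$ to all of $\mc U$.

\begin{lemma}\label{lem:two}
For each compact $\mc K\subset\mc U$ there are $K,q>0$ such that, for all
$f_1,f_2\in\mc P$,
\begin{equation*}
\sup_{\mc K}|f_1-f_2|\;\leq\;K\,\big(\sup_J|f_1-f_2|\big)^q\,.
\end{equation*}
\end{lemma}

\begin{proof}
Choose a bounded simply connected domain $W\supset\mc K\cup J$ with closure in $\mc U$.
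The functions of $\mc P$ are uniformly bounded on $W$. The harmonic measure of $J$ in
$W\setminus J$ is bounded below on $\mc K\setminus J$ by some $q>0$. The claim is then the
two-constants theorem, that is, the maximum principle for $\log|f_1-f_2|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Membership in $\mc P$ is given by Lemmas~\ref{lem:stable} and~\ref{lem:A2}. The bound
$\mu\leq C\omega$ follows from $\log(1+\omega T)\leq\omega T$, and $\mu_\ci\leq\mu$ is
Proposition~\ref{prop:lower}. For $\omega>0$, the bound $C\mu_*\leq\mu_\ci$ follows from
$\sinh^2s\geq s^2$ and Dirichlet's principle. For $\omega<0$ it follows by taking
$h=\theta u$ in \eqref{eq:circ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circ}]
Since $\kappa(G^\theta)\leq\bar\kappa(G)$, Proposition~\ref{prop:main} gives
$|\mu-\mu_\ci|\leq C\bar\kappa^{1/6}$ on $J$. Lemma~\ref{lem:two} then gives
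\eqref{eq:circbound}. Differentiating $\mu(e^\lambda-1)$ twice shows that
$F=1+\mu''(0)/C$. The last assertion follows from Proposition~\ref{prop:fano} and
Lemma~\ref{lem:A1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
We keep the notation of Section~\ref{s5} and put $\sigma_e=\theta\nabla_eu$. The function
$h-\theta u$ vanishes at the terminals, so
$\sum_ec_e\vartheta_e^2=C\theta^2+\sum_ec_e(\vartheta_e-\sigma_e)^2$. Using
$\sin^2s\geq s^2-s^4/3$ and \eqref{eq:sumg}, we obtain
\begin{equation}\label{eq:compare}
C\theta^2\;\geq\;E_\ci(\theta)\;\geq\;
C\theta^2+\sum_ec_e(\vartheta_e-\sigma_e)^2-\frac13\sum_ec_e\vartheta_e^4\,.
\end{equation}
In particular $\sum_ec_e(\vartheta_e-\sigma_e)^2\leq\frac13\sum_ec_e\vartheta_e^4$. Moreover
$\vartheta_e^4\leq8\sigma_e^4+32\,\theta^2(\vartheta_e-\sigma_e)^2$. These two bounds imply
\begin{equation*}
\sum_ec_e\vartheta_e^4\;\leq\;9\,C\theta^4\delta(G)\,.
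\end{equation*}
It follows that $\delta(G^\theta)\leq18\,\delta(G)$, and so
$\kappa(G^\theta)\leq9\,\delta(G)^{1/5}$ by Lemma~\ref{lem:anchor}. By \eqref{eq:compare} and
Proposition~\ref{prop:main},
\begin{equation*}
0\;\leq\;C\theta^2-E(\theta)\;\leq\;3\,C\theta^4\delta+120\,C\theta^2\delta^{1/30}\,.
\end{equation*}
Thus $|\mu/C-\mu_*|\leq\delta^{1/30}$ on $J$, and Lemma~\ref{lem:two} gives \eqref{eq:univ}.

This proves that (i) implies (ii). Next, (ii) implies (iii) by weak compactness and the
uniqueness of the measure in \eqref{eq:P}. Since $F=1-\int T\,dm_G$ and
$\int T\,dm_*=2/3$, (iii) implies (iv). Finally, (iv) implies (i) by
Proposition~\ref{prop:fano}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:slow}]
Lemma~\ref{lem:anchor}, applied to each network $G'$ in the definition of $\bar\kappa$,
gives $\bar\kappa(G)\leq1/(2\sqrt M)+2Cr_M(G)$. So (i) follows from Theorem~\ref{thm:circ}.

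In case (ii), for fixed $M$ and large $n$ every bond has an $M$-anchor made of at most $M$
unit bonds. Also $nC_n\to(1+\sum_i\alpha_i^{-1})^{-1}$, so (i) applies. The minima in
\eqref{eq:circ} are $O(1/n)$. Hence the increments of a minimizer on the unit bonds tend
to zero uniformly, and on those bonds $\sinh^2s$ and $\sin^2s$ may be replaced by $s^2$.
If these increments add up to $\theta_0$, their least cost is $\theta_0^2/(n-k)$. This gives
the limit of $n\mu_\ci$. The cumulants converge by Vitali's theorem.

For (iii), let $\widetilde G$ be the new network and $N=N_n$. Its effective conductance is
$NC_n$. The additional bonds add non-negative terms to $H_\theta$, and they cost nothing in
\eqref{eq:circ} if the same $h$ is used on all the copies. Hence, on $J$,
\begin{equation*}
N\mu_{\ci,G_n}\;\leq\;\mu_{\ci,\widetilde G}\;\leq\;\mu_{\widetilde G}\;\leq\;N\mu_{G_n}\,.
\end{equation*}
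The claim follows from (ii) and Lemma~\ref{lem:two}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ldp}]
By weak compactness $\mu_\infty\in\mc P$, so $\lambda\mapsto\mu_\infty(\omega(\lambda))$ is
finite and differentiable on $\bb R$. By \eqref{eq:finite} it is the limit of
$(t_nC_n)^{-1}\log\bb E[e^{\lambda Q_{t_n}}]$. The G\"artner--Ellis theorem
\cite[Theorem~2.3.6]{DZ} applies.
\end{proof}

\appendix
\section{Auxiliary results on the circuit functional}

\begin{lemma}\label{lem:A1}
For $\omega>-1/2$, $\omega\neq0$, the minimizer in \eqref{eq:circ} is unique, takes values
in $(0,\theta)$ on $V$, and is a critical point. The function $\mu_\ci$ is real analytic on
$(-1/2,\infty)$, and $\mu_\ci''(0)=\frac23C(\delta-1)$.
\end{lemma}

\begin{proof}
Let $r=\mu_*(\omega)$, so that $r>-\pi^2/16$. The function
$\Lambda(r,s)=\sinh^2(\sqrt r\,s)/r=s^2+\frac13rs^4+\cdots$ is entire. Writing $h=\theta v$,
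we have
\begin{equation*}
\mu_\ci(\omega)\;=\;r\,\min_v\sum_ec_e\,\Lambda(r,\nabla_ev)\,,
\end{equation*}
where $v$ takes values in $[0,1]$, $v_a=1$ and $v_b=0$. For $|s|\leq1$ we have
$\partial_s^2\Lambda=2\cosh(2\sqrt r\,s)>0$. So the sum has a positive definite Hessian and a
unique minimizer. If $v_x=1$ at a site, minimality forces $v=1$ at all its neighbours. By
connectedness this reaches $b$, a contradiction. The value $0$ is excluded in the same way.

By the implicit function theorem the minimizer is analytic in $r$, and it equals $u$ at
$r=0$. Hence $\mu_\ci=Cr+\frac13C\delta r^2+O(r^3)$. It remains to substitute
$r=\omega-\frac13\omega^2+O(\omega^3)$.
\end{proof}

\begin{lemma}\label{lem:A2}
We have $\mu_\ci/C\in\mc P$.
\end{lemma}

\begin{proof}
Let $G_M$ be obtained by replacing each site with $M$ copies. Copies of $x$ and $y$ are
joined with conductance $c_{xy}/M^2$, a copy of $x$ is joined to the terminal $z$ with
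conductance $c_{xz}/M$, and two copies of the same site are joined with conductance one.
The effective conductance is still $C$. Fix $0<\theta<\pi/2$, and let $E_M$ be the ground
state energy for $G_M$. Product states give $E_M\leq-\mu_\ci(-\sin^2\theta)$.

For a lower bound, drop the bonds between copies of the same site. What remains of
$H_\theta$ is
\begin{equation}\label{eq:classical}
\frac12\sum_{e=\{x,y\}}c_e\,(1-\mathbf n_x\cdot\mathbf n_y)\,.
\end{equation}
Here $\mathbf n_x$, for $x\in V$, is the average of the vectors of Pauli matrices of the
copies of $x$, and $\mathbf n_a,\mathbf n_b$ are fixed unit vectors of $\bb R^3$ forming an
angle $2\theta$. Lieb's inequality \cite{Lieb} states that a Hamiltonian which is affine in
each of a family of spins of sizes $S_x$ is bounded below by its minimum over classical
vectors of lengths $S_x+1$. The total spin of $M$ copies is at most $M/2$. So $E_M$ is at
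least the minimum of \eqref{eq:classical} over vectors $\mathbf n_x\in\bb R^3$ of length at
most $1+2/M$.

As $M\to\infty$ this tends to the minimum over the unit ball. That minimum is attained at
unit vectors, because \eqref{eq:classical} is affine in each $\mathbf n_x$. Given unit
vectors, let $h_x$ be the smaller of $\theta$ and half the angle between $\mathbf n_x$ and
$\mathbf n_b$. Then $\frac12(1-\mathbf n_x\cdot\mathbf n_y)\geq\sin^2(h_x-h_y)$. Hence
$E_M\to-\mu_\ci(-\sin^2\theta)$.

By Lemmas~\ref{lem:omega} and~\ref{lem:stable} and weak compactness, $\mu_\ci/C$ agrees on
$(-1,0)$ with a function of $\mc P$. Both are analytic on $(-1/2,\infty)$ by
Lemma~\ref{lem:A1}, so they agree on $(-1,\infty)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABDS} E.~Akkermans, T.~Bodineau, B.~Derrida, O.~Shpielberg. Universal current
fluctuations in the symmetric exclusion process and other diffusive systems. \emph{EPL} 103
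(2013), 20001.
\bibitem{BDGJL} L.~Bertini, A.~De Sole, D.~Gabrielli, G.~Jona-Lasinio, C.~Landim. Non
equilibrium current fluctuations in stochastic lattice gases. \emph{J. Stat. Phys.} 123 (2006).
\bibitem{BGL} L.~Bertini, D.~Gabrielli, C.~Landim. Concurrent Donsker--Varadhan and
hydrodynamical large deviations. \emph{Ann. Probab.} 51 (2023).
\bibitem{BD} T.~Bodineau, B.~Derrida. Current fluctuations in nonequilibrium diffusive
systems: an additivity principle. \emph{Phys. Rev. Lett.} 92 (2004), 180601.
\bibitem{BL} T.~Bodineau, M.~Lagouge. Large deviations of the empirical currents for a
boundary-driven reaction diffusion model. \emph{Ann. Appl. Probab.} 22 (2012).
\bibitem{BBL} J.~Borcea, P.~Br\"and\'en, T.~M.~Liggett. Negative dependence and the geometry
of polynomials. \emph{J. Amer. Math. Soc.} 22 (2009), 521--567.
\bibitem{DZ} A.~Dembo, O.~Zeitouni. \emph{Large Deviations Techniques and Applications}.
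Second edition, Springer, 1998.
\bibitem{DDR} B.~Derrida, B.~Dou\c cot, P.-E.~Roche. Current fluctuations in the
one-dimensional symmetric exclusion process with open boundaries. \emph{J. Stat. Phys.} 115
(2004), 717--748.
\bibitem{DHS} B.~Derrida, O.~Hirschberg, T.~Sadhu. Large deviations in the symmetric simple
exclusion process with slow boundaries. \emph{J. Stat. Phys.} 182 (2021).
\bibitem{Dor} O.~N.~Dorokhov. On the coexistence of localized and extended electronic states
in the metallic phase. \emph{Solid State Commun.} 51 (1984).
\bibitem{EFGNT} D.~Erhard, T.~Franco, P.~Gon\c calves, A.~Neumann, M.~Tavares.
Non-equilibrium fluctuations for the SSEP with a slow bond. arXiv:1809.04367.
\bibitem{GTB} C.~W.~Groth, J.~Tworzyd\l o, C.~W.~J.~Beenakker. Electronic shot noise in
fractal conductors. \emph{Phys. Rev. Lett.} 100 (2008).
\bibitem{JM} M.~Jara, O.~Menezes. Non-equilibrium fluctuations of interacting particle
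systems. arXiv:1810.09526.
\bibitem{LIW} V.~Lecomte, A.~Imparato, F.~van Wijland. Current fluctuations in systems with
diffusive dynamics, in and out of equilibrium. \emph{Prog. Theor. Phys. Suppl.} 184 (2010).
\bibitem{LLY} H.~Lee, L.~S.~Levitov, A.~Yu.~Yakovets. Universal statistics of transport in
disordered conductors. \emph{Phys. Rev. B} 51 (1995).
\bibitem{Lieb} E.~H.~Lieb. The classical limit of quantum spin systems. \emph{Comm. Math.
Phys.} 31 (1973), 327--340.
\bibitem{Liggett} T.~M.~Liggett. Distributional limits for the symmetric exclusion process.
\emph{Stochastic Process. Appl.} 119 (2009).
\bibitem{N} Yu.~V.~Nazarov. Limits of universality in disordered conductors. \emph{Phys. Rev.
Lett.} 73 (1994).
\bibitem{NB} Yu.~V.~Nazarov, D.~A.~Bagrets. Circuit theory for full counting statistics in
multiterminal circuits. \emph{Phys. Rev. Lett.} 88 (2002).
\bibitem{SJSS} S.~Saha, S.~Jangid, K.~Sharma, T.~Sadhu. Effect of slow bonds on current
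fluctuations in the symmetric simple exclusion process. arXiv:2605.26069.
\bibitem{Spohn} H.~Spohn. Long range correlations for stochastic lattice gases in a
non-equilibrium steady state. \emph{J. Phys. A} 16 (1983).
\bibitem{VR} A.~Vandenberg-Rodes. A limit theorem for particle current in the symmetric
exclusion process. \emph{Electron. Commun. Probab.} 15 (2010).
\end{thebibliography}
\end{document}
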